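\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\algvol}{\mathrm{algvol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The simplicial volume lost in filling a hyperbolic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite volume hyperbolic $n$--manifold with torus cusps, and let $X$ be a $2\pi$--filling of $V$. Fujiwara and Manning showed that $0<\|X\|\le \Vol(V)/v_n$, and conjectured that the upper bound is approached but never attained. We prove this conjecture. For $n\ge4$ we also determine the size of the gap. Up to a factor depending only on $n$, it equals $\sum_i A_i/\ell_i^{\,n-1}$, where $A_i$ is the volume of the $i$th cusp cross-section and $\ell_i$ is the length of the shortest closed geodesic collapsed in it. This extends to all higher dimensions the order of magnitude in the Neumann--Zagier formula.
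\end{abstract}

\maketitle

\section{Introduction}

The simplicial volume $\|X\|$ of a closed oriented manifold or pseudomanifold is the infimum of the $l^1$--norms of its real fundamental cycles \cite{Gr}. If $V$ is a finite volume hyperbolic $n$--manifold with compact core $M$, the relative version satisfies $\|M,\partial M\|=\Vol(V)/v_n$, where $v_n$ is the volume of a regular ideal simplex in $\bH^n$. In dimension $3$, Thurston proved that Dehn filling strictly lowers this number, by an amount which tends to zero as the slopes become long \cite{Th}. The convergence comes from hyperbolic structures on the filled manifolds, and these are not available in higher dimensions. We show that the simplicial volume nevertheless behaves in the same way.

Throughout, $V$ is an oriented finite volume hyperbolic $n$--manifold, $n\geq3$, with $m\ge1$ cusps, all having torus cross-sections. Removing disjoint horospherical cusp neighborhoods leaves a compact manifold $M$ bounded by flat tori $N_1,\ldots,N_m$.

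\begin{definition}[\cite{FM1,FM2}]
Choose totally geodesic tori $T_i\subseteq N_i$ of positive dimension. The \emph{filling} $X=M(T_1,\ldots,T_m)$ is obtained from $M$ by collapsing each parallel copy of each $T_i$ to a point. Let $\ell_i$ be the length of a shortest closed geodesic in $T_i$. If all $\ell_i>2\pi$, then $X$ is a \emph{$2\pi$--filling}.
\end{definition}

A filling is a closed oriented pseudomanifold, and it is a manifold when all the $T_i$ are circles. Fujiwara and Manning proved the following.

\begin{theorem}[{\cite[Theorem 1.5]{FM2}}]\label{t:FM}
Every $2\pi$--filling $X$ satisfies $0<\|X\|\le\Vol(V)/v_n$.
\end{theorem}

They conjectured that both parts of the next question have positive answers \cite[Conjecture 1.8 and Question 1.9]{FM2}.

\begin{question}\label{q:FM}
Is $\|X\|$ always strictly less than $\Vol(V)/v_n$? Does it approach $\Vol(V)/v_n$ as all the $\ell_i$ tend to infinity?
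\end{question}

To describe what is known, let $A_i$ be the $(n-1)$--volume of $N_i$ and put
\[ \Theta=\sum_{i=1}^m \frac{A_i}{\ell_i^{\,n-1}} .\]
This number does not depend on the choice of cusp neighborhoods.
\begin{itemize}
\item For ordinary Dehn fillings of a fixed $3$--manifold, Neumann and Zagier showed that the volume lost is asymptotic to $\pi^2\Theta$ \cite{NZ}. Estimates which are uniform in $V$ appear in \cite{HK,FKP,Vi}.
\item The upper bound of Theorem \ref{t:FM} holds without the $2\pi$ condition \cite{BBFIPP}. Petrosyan and Sun extended the theorem to group theoretic Dehn fillings \cite{PS}. These results give neither strictness nor convergence.
\item Song answered the analogue of Question \ref{q:FM} for a different invariant, the spherical volume \cite{So}.
\end{itemize}

Our main result answers Question \ref{q:FM}, and for $n\geq 4$ it determines the gap up to a dimensional constant.

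\begin{theorem}\label{t:main}
For each $n\ge3$ there is a constant $C_n>0$, depending only on $n$, with the following properties.
\begin{enumerate}
\item\label{upper} Every filling $X$ satisfies
\[ v_n\|X\|\le \Vol(V)-\Theta/C_n. \]
\item\label{lower} If $n\ge4$, every $2\pi$--filling $X$ satisfies
\[ v_n\|X\|\ge \Vol(V)-C_n\Theta. \]
\item\label{three} If $n=3$, every $2\pi$--filling $X$ satisfies
$(v_3+C_3e^{-r})\|X\|\ge\Vol(V)-C_3e^{2r}\Theta$ for all $r\ge C_3$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Both parts of Question \ref{q:FM} have the answer ``yes.'' Moreover, if $n\geq4$ and $\ell=\min_i\ell_i>2\pi$, then
\[ 1-\frac{(n-1)C_n}{\ell^{\,n-1}}\ \le\ \frac{v_n\|X\|}{\Vol(V)}\ <\ 1 .\]
\end{corollary}
\begin{proof}
The $i$th cusp has volume $A_i/(n-1)$, so $0<\Theta\le(n-1)\ell^{1-n}\Vol(V)$. Now apply Theorem \ref{t:main}. When $n=3$, let $\ell\to\infty$ and then $r\to\infty$.
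\end{proof}

\begin{remark}
The aspherical homology $4$--spheres of Ratcliffe and Tschantz \cite{RT} are $2\pi$--fillings of a single cusped manifold. Along any sequence of them in which all the filling slopes become long, the simplicial volumes converge strictly from below. In particular they take infinitely many values.
\end{remark}

We do not compute the constants, and for $n=3$ we do not obtain a lower bound of the sharp order. It would be interesting to know whether there is an exact analogue of the coefficient $\pi^2$.

\begin{question}
Fix $V$ with $n\ge4$, and consider fillings along circles. Does the ratio $(\Vol(V)-v_n\|X\|)/\Theta$ converge as $\min_i\ell_i\to\infty$?
\end{question}

\subsection{Outline}
Section \ref{s:dual} recalls the dual description of $\|X\|$ and Thurston's smearing construction. In Section \ref{s:upper} we prove the upper bound. Deep in a cusp, a simplex and its mirror image have almost the same vertices modulo the filling relation, and we perturb the smeared cycle there so that they cancel.

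The lower bounds are proved in Section \ref{s:lower}. We use Kleiner's barycentric simplices \cite{Kl}, together with a Jacobian estimate of the kind introduced by Besson, Courtois and Gallot \cite{BCG} and applied to simplicial volume in \cite{LS}. Such a simplex can exceed $v_n$ in volume only slightly, and only when one of its vertices lies in the direction of a filled cusp. We then show that an efficient cycle contains few such simplices. This step was suggested by the equidistribution of efficient cycles due to Jungreis and Kuessner \cite{Ju,Ku} (see also \cite{FGM}). As in those papers and in \cite{FFM}, the underlying fact is that regular ideal simplices do not tile $\bH^n$ for $n\geq4$. Appendix \ref{a:stab} proves a stability theorem for the regular ideal simplex. Appendix \ref{a:equi} deduces the equidistribution estimate we need from a theorem of Bourgain and Gamburd.

\section{Duality and smearing}\label{s:dual}

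The letter $C$ denotes a positive constant which depends only on $n$ and may change from line to line. The same goes for constants implicit in $O(\cdot)$.

Write $V=\Gamma\backslash\bH^n$, and let $\mc P$ be the set of parabolic fixed points. The stabilizer $\Gamma_p$ of $p\in\mc P$ acts on horospheres at $p$ by translations. The group $\bar\Gamma=\pi_1X$ is the quotient of $\Gamma$ by the normal closure of the groups $\pi_1T_i$. For $p$ above the $i$th cusp, let $\tau_p\in\Gamma_p$ be conjugate to a shortest nontrivial element of $\pi_1T_i$. Thus $\tau_p$ is trivial in $\bar\Gamma$.

Let $G=\mathrm{Isom}(\bH^n)$, with orientation character $\sgn\colon G\to\{\pm1\}$. Haar measure is bi-invariant, and we normalize it so that $\Gamma\backslash G$ has mass $\Vol(V)$. For an $(n+1)$--tuple $x$ of finite or ideal points, $\algvol(x)$ is the signed volume of the geodesic simplex it spans. By Haagerup and Munkholm \cite{HM}, $|\algvol(x)|\le v_n$, with equality exactly for regular ideal simplices.

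\subsection{Bounded cocycles}
Let $S=\Gamma\sqcup\mc P$, and let $\bar S$ be its quotient by the kernel of $\Gamma\to\bar\Gamma$. Choose an equivariant Borel map $\pi\colon\bH^n\to S$ with finite image on compact sets, which sends each closed horoball covering a cusp to its center and sends everything else to $\Gamma$. It induces an equivariant map from the universal cover $\tilde X$ to $\bar S$. Applying this map to vertices turns invariant cochains on $\bar S$ into singular cochains on $X$.

The stabilizers of $\bar\Gamma$ on $\bar S$ are abelian. Bounded alternating invariant cochains on a set with amenable stabilizers compute the bounded cohomology of the group isometrically, and $H_b^*(X)=H^*_b(\bar\Gamma)$ isometrically \cite{Gr,BBFIPP,Fr}. Duality therefore gives
\begin{equation}\label{e:dual}
\|X\|=\sup_\varphi\ \langle\varphi,[X]\rangle,
\end{equation}
where $\varphi$ ranges over the alternating $\bar\Gamma$--invariant cocycles $\bar S^{n+1}\to[-1,1]$. We use $\pi$ to regard $\varphi$ as a $\Gamma$--invariant Borel cocycle on $\bH^n\sqcup\mc P$. Its value does not change when any single argument is moved by a power of some $\tau_p$.

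\subsection{Smearing}
The next lemma is a form of Thurston's smearing construction \cite{Th}; compare the transfer formula in \cite{BBI}.

\begin{lemma}\label{l:smear}
For $\varphi$ as above and $x\in(\bH^n)^{n+1}$,
\[ \int_{\Gamma\backslash G}\sgn(g)\,\varphi(gx)\,dg=\algvol(x)\,\langle\varphi,[X]\rangle. \]
\end{lemma}
\begin{proof}
Since $\varphi$ is alternating, it vanishes on constant tuples, and $\langle\varphi,[X]\rangle=\langle\varphi,[M,\partial M]\rangle$. Let $D_*$ be the real chain complex of tuples in $S$, modulo the tuples $(p,\ldots,p)$ with $p\in\mc P$. It is free over $\bR\Gamma$. By the five lemma, $\pi$ induces a homology isomorphism to $D_*$ from the singular complex of $\bH^n$ relative to the horoballs. Hence the coinvariants of $D_*$ compute $H_*(M,\partial M)$.

The tuples $\pi(gx)$ fall into finitely many $\Gamma$--orbits, so $z_x=\int\sgn(g)\,\pi(gx)\,dg$ is a finite chain. It is a cycle, because each face of $x$ is fixed by a reflection. Thus $[z_x]=\alpha[M,\partial M]$ for some $\alpha\in\bR$.

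To find $\alpha$, identify $\Gamma\subset S$ with an orbit in $\bH^n$. Then $\algvol$ is a cocycle on $D_*$, and its value on the fundamental class is $\Vol(V)$. By the prism formula, $\algvol\circ\pi-\algvol$ is the coboundary of a bounded invariant Borel cochain on $\bH^n$. Such a coboundary integrates to zero, by the same reflections. So $\alpha\Vol(V)=\int\sgn(g)\,\algvol(gx)\,dg=\algvol(x)\Vol(V)$.
\end{proof}

\section{The upper bound}\label{s:upper}

Let $\mc E$ be the set of edges of the standard $n$--simplex, and let $L$ be large. For $x\in(\bH^n)^{n+1}$ and $a\in\mc E$, let $m_a(x)$ be the midpoint of the corresponding edge of $x$, and let $L_a$ be its length. The \emph{shape} of $x$ is the vector $t\in\bR^{\mc E}$ defined by
\[ \cosh(L_a/2)=e^{t_a}\cosh(L/2). \]

\begin{lemma}\label{l:shapes}
There are $\epsilon_0\le1\le C_0$, depending only on $n$, so that the following holds for all large $L$. There is a smooth family of positively oriented simplices $x(t)$ of shape $t$, for $t\in[-\epsilon_0,\epsilon_0]^{\mc E}$, such that:
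\begin{enumerate}
\item The points $m_a(x(t))$ lie within $C_0$ of a fixed point $o$, and are $C_0$--Lipschitz functions of $t$.
\item In the coordinates $(g,t)\mapsto gx(t)$, the product volume on $(\bH^n)^{n+1}$ is $J(t)\,dg\,dt$, where $\max J\le2\min J$.
\end{enumerate}
Given $j$, the family can be chosen so that the face opposite the $j$th vertex depends only on the $t_a$ with $j\notin a$.
\end{lemma}
\begin{proof}
Put $\kappa=1/(2\cosh^2(L/2))$, and multiply the vertices by $\sqrt\kappa$ in the hyperboloid model. A simplex of shape $t$ becomes a tuple of vectors with
\[ \langle v_i,v_i\rangle=-\kappa,\qquad\langle v_i,v_k\rangle=\kappa-e^{2t_{ik}}. \]
At $(\kappa,t)=(0,0)$ this Gram matrix is nondegenerate and Lorentzian, as is the Gram matrix of each face. So near $(0,0)$ we can choose the $v_i$ smoothly in $(\kappa,t)$, choosing those of the given face first. The midpoints are the normalizations of the timelike vectors $v_i+v_k$, which gives (1).

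The measure induced by Lebesgue measure and the function $\langle v,v\rangle$ on the level set $\langle v,v\rangle=-\kappa$ is a multiple of hyperbolic volume. It varies smoothly up to $\kappa=0$. So $J$, after division by a constant depending on $\kappa$, is positive and continuous near $(0,0)$. This gives (2).
\end{proof}

By right invariance of Haar measure, the integrals below do not depend on the choice of family.

\begin{proof}[Proof of Theorem \ref{t:main}(\ref{upper})]
Let $0<\eta\le\epsilon\le\epsilon_0$; both will be chosen depending only on $n$. Let $B_p$ be the horoball at $p$ on whose boundary $\tau_p$ translates by $\eta$. By the Margulis lemma we can take $\eta$ so small that distinct $B_p$ are more than $10C_0$ apart. The image of $\bigcup B_p$ in $V$ has volume
\[ \Theta'=\eta^{n-1}\Theta/(n-1). \]
Let $f(y)=\min\{1,d(y,\bH^n\smallsetminus\bigcup B_p)\}$. Let $\mc T\subset\Gamma\backslash G$ be the set of $g$ for which $go$ is within $C_0+1$ of some $\partial B_p$. Its measure is at most $C\Theta'$.

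We will perturb the length of each edge of the regular simplex with probability equal to the value of $f$ at its midpoint. For $I\subseteq\mc E'\subseteq\mc E$ put
\[ W_{I,\mc E'}(x)=\prod_{a\in I}f(m_a(x))\prod_{a\in\mc E'\smallsetminus I}\bigl(1-f(m_a(x))\bigr). \]
Let $\nu_I$ be the uniform probability measure on $[-\epsilon,\epsilon]^I\times\{0\}\subset\bR^{\mc E}$. Define finite signed measures on $\Gamma\backslash(\bH^n)^{n+1}$ by
\begin{align*}
z_0(\psi)&=\int_{\Gamma\backslash G}\sgn(g)\,\psi(gx(0))\,dg,\\
z(\psi)&=\sum_{I\subseteq\mc E}\int_{\Gamma\backslash G}\int\sgn(g)\,W_{I,\mc E}(gx(t))\,\psi(gx(t))\,d\nu_I(t)\,dg .
\end{align*}
Write $\|z\|$ for the total variation. Fix a cocycle $\varphi$ as in \eqref{e:dual}.

\begin{claim}\label{c:cost}
$\|z\|\le\Vol(V)+C\epsilon\Theta'$, and $|z(\varphi)-z_0(\varphi)|\le C\epsilon\Theta'$.
\end{claim}
\begin{proof}
For fixed $x$, the numbers $W_{I,\mc E'}(x)$ with $I\subseteq\mc E'$ add up to $1$. Changing $t$ by $O(\epsilon)$ moves the midpoints by $O(\epsilon)$. If $g\notin\mc T$, then $f$ is constant on the ball of radius $C_0$ about $go$. So whenever $t'\in[-\epsilon,\epsilon]^{\mc E}$ vanishes on $\mc E'$,
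\begin{equation}\label{e:one}
\sum_{I\subseteq\mc E'}\int W_{I,\mc E'}(gx(t'+t))\,d\nu_I(t)=1+O(\epsilon)\,\mathbf 1_{\mc T}(g).
\end{equation}
Taking $\mc E'=\mc E$ gives the bound on $\|z\|$.

Next let $b$ be an invariant Borel function on $n$--tuples with $|b|\le1$. Fix $j$, and let $\mc E'$ be the set of edges containing $j$. Choose the family so that the $j$th face $F(t')$ depends only on the coordinates outside $\mc E'$. By \eqref{e:one}, the integral against $z$ of $b$ applied to the $j$th face is
\[ \sum_{I\subseteq\mc E\smallsetminus\mc E'}\iint\sgn(g)\,W_{I,\mc E\smallsetminus\mc E'}(gF(t'))\,b(gF(t'))\,dg\,d\nu_I(t')+O(\epsilon\Theta'). \]
The integral over $g$ vanishes, since $F(t')$ is fixed by a reflection. Thus $|z(\delta b)|\le C\epsilon\Theta'$. Similarly $z_0(\delta b)=0$.

Now put $b(F)=\varphi(p,F)$ if $B_p$ is the unique horoball within $2C_0$ of an edge midpoint of $F$, and put $b(F)=0$ if there is no such unique horoball. The measure $z-z_0$ is carried by simplices $x$ with a midpoint in some $B_p$. For these, the cocycle identity on $(p,x)$ says that $\varphi(x)=\delta b(x)$. Hence $z(\varphi)-z_0(\varphi)=z(\delta b)$.
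\end{proof}

\begin{claim}\label{c:gain}
$z(\varphi)\le\|z\|-\Theta'/C$.
\end{claim}
\begin{proof}
Fix $p$. Use upper half-space coordinates $(u,h)$ in which $B_p=\{h\ge1\}$, so that $\tau_p$ is translation by a vector $\tau$ of length $\eta$. For the edge joining $(u,h)$ to $(u',h')$, put $D=\sqrt{|u-u'|^2+(h+h')^2}$. Its length $L_a$ and the height of its midpoint satisfy
\begin{equation}\label{e:height}
\cosh(L_a/2)=\frac{D}{2\sqrt{hh'}},\qquad h(m_a)=\frac{\sqrt{hh'}}{h+h'}\,D\le\frac D2.
\end{equation}

For a tuple with vertices $(u_i,h_i)$, write $\langle u_i-u_0,\tau\rangle/\eta^2=k_i+\theta_i$ with $k_i\in\bZ$ and $-\frac12\le\theta_i<\frac12$. Let $\Phi$ replace each $u_i$ by $u_i-2k_i\tau$. This is a volume preserving involution of $(\bH^n)^{n+1}$. It commutes with $\Gamma_p$, and $\varphi\circ\Phi=\varphi$. The tuple $\Phi(x)$ differs from the mirror image of $x$, in the vertical hyperplane through $x_0$ orthogonal to $\tau$, by moving each vertex horizontally by at most $\eta$.

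Let $\Omega$ be the set of positively oriented tuples with all $|t_a|\le\epsilon/2$ and all midpoints at height at least $4$. Let $x\in\Omega$. By \eqref{e:height} every edge has $D\ge8$. Along the linear path from the mirror image of $x$ to $\Phi(x)$, each $D$ therefore changes by a factor between $1-\eta/4$ and $1+\eta/4$. So throughout this path $|t_a|\le\epsilon$, and the midpoints have height at least $3$. In particular the simplices on the path are nondegenerate, and $\Phi(x)$ is negatively oriented.

On $\Omega\sqcup\Phi(\Omega)$ the function $f$ is $1$ at all midpoints, so only $I=\mc E$ contributes to $z$. The quotient of this set by $\Gamma_p$ embeds in $\Gamma\backslash(\bH^n)^{n+1}$. There $z$ has density $\pm(2\epsilon)^{-|\mc E|}/J(t)$, with sign $+$ on $\Omega$ and $-$ on $\Phi(\Omega)$. Since $\varphi\circ\Phi=\varphi$ and $\max J\le2\min J$, the integral of $\varphi$ over this set falls short of its total variation by at least
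\[ z(\Gamma_p\backslash\Omega)\ \ge\ 2^{-|\mc E|-1}\,\Vol\bigl(\Gamma_p\backslash\{h\ge4e^{C_0}\}\bigr)\ \geq\ \Vol(\Gamma_p\backslash B_p)/C. \]
Sum over the cusps.
\end{proof}

The constants in the two claims are independent of $\epsilon$, $\eta$ and $L$. So we can fix $\epsilon$, and then $\eta$, depending only on $n$, so that $z_0(\varphi)\le\Vol(V)-\Theta/C$. By Lemma \ref{l:smear}, $z_0(\varphi)=\algvol(x(0))\langle\varphi,[X]\rangle$. As $L\to\infty$, $\algvol(x(0))$ tends to $v_n$. The result follows from \eqref{e:dual}.
\end{proof}

\section{The lower bound}\label{s:lower}

Let $X$ be a $2\pi$--filling. Shrinking the cusps changes neither $X$ nor $\Theta$, so we assume $2\pi<\ell_i\le7$. Then $\sum A_i\le C\Theta$. By \cite[Theorem 2.7 and Proposition 2.8]{FM1}, applied to slightly smaller cusps, $X$ has a complete locally CAT$(0)$ path metric which is the hyperbolic metric on $M$. We need nothing else about this metric. See \cite{BH} for the basic properties of CAT$(0)$ spaces.

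Let $\mc H$ be the family of closed horoballs covering the cusps, and let $\mc N\subset\bH^n$ be the complement of their union. There is an equivariant local isometry $\mc N\to\tilde X$. Let $\mc D$ be the complement of its image, and let $U$ be the set of points at distance more than $3$ from $\mc D$. Local geodesics in $\tilde X$ are geodesics, so each convex subset of $\mc N$ embeds isometrically as a convex subset of $\tilde X$. We identify such a set with its image.

\subsection{A cocycle}
Fix a $\bar\Gamma$--orbit $Y\subset\mc D$. For $x\in Y$ and $y\notin\mc D$, let $u_x(y)$ be the initial unit vector of the geodesic from $y$ to $x$. The function $d(\cdot,x)$ is convex, and its derivative at $y$ in the direction $w$ is $-\langle u_x(y),w\rangle$. We also regard $u_x$ as a vector field on $\mc N$. For $\xi\in\partial\bH^n$, let $u_\xi$ be the unit vector field on $\bH^n$ pointing at $\xi$.

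\begin{lemma}\label{l:dir}
Let $y_0\in\mc N$, and let $\gamma$ be the line in $\bH^n$ with $\gamma(0)=y_0$ and $\gamma'(0)=u_x(y_0)$. Put $\xi=\gamma(\infty)$. Let $r>0$, and let $\Pi$ be the hyperplane orthogonal to $\gamma$ at $\gamma(r)$. Suppose a compact convex set $Q\subset\mc N$ contains $y_0$ and the unit ball about $\gamma(r)$. If $y\in Q$ lies on the same side of $\Pi$ as $y_0$, at distance $h>0$ from $\Pi$, and if $\sinh d(y,\gamma)\le\cosh h$, then
\[ |u_x(y)-u_\xi(y)|\le\frac{4\sinh d(y,\gamma)}{\sinh 2h}. \]
\end{lemma}
\begin{proof}
Put $p=\gamma(r)$, and let $\rho$ be the distance from $p$ to the foot of the perpendicular from $y$ to $\Pi$. Then $\sinh d(y,\gamma)=\cosh h\sinh\rho$, so $\rho<1$.

Let $Z\subset\tilde X$ be the closed ball about $x$ whose boundary passes through $p$. The point of the convex set $Z\cap Q$ nearest to $y_0$ is $p$, so $Z\cap Q$ lies on the far side of $\Pi$. Let $q$ be the point of $Z\cap Q$ nearest to $y$. The angle at $q$ between $y$ and $p$ is at least $\pi/2$ (or $q=p$), so
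\[ \cosh d(y,q)\cosh d(q,p)\le\cosh d(y,p)=\cosh h\cosh\rho. \]
As $d(y,q)\ge h$, we get $d(q,p)\le\rho$. Thus $q$ is interior to $Q$. By convexity it is the nearest point to $y$ in all of $Z$, and so $u_x(y)$ points at $q$.

The segment $[y,q]$ reaches $\Pi$ within distance $d(y,p)$. Its angle with the perpendicular from $y$ to $\Pi$ is therefore at most $\alpha$, where $\tan\alpha=\tanh\rho/\sinh h$. The same holds for $u_\xi(y)$, as we see by replacing $Z$ with the horoball at $\xi$ through $p$. So $|u_x(y)-u_\xi(y)|\le2\alpha\le2\sinh\rho/\sinh h$.
\end{proof}

Apply the lemma with $y_0\in U$, $r=2$, and $Q$ the ball of radius $3$ about $y_0$. We have $\nabla u_\xi=-(I-u_\xi\otimes u_\xi)$ and $4/\sinh4<1/2$. It follows that $u_x$ is locally $C$--Lipschitz on $U$, and that
\begin{equation}\label{e:hess}
\Hess\, d(\cdot,x)\ge\tfrac12(I-u_x\otimes u_x)\qquad\text{on }U.
\end{equation}
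This holds almost everywhere, and also as a differential inequality along every geodesic.

From now on $x=(x_0,\ldots,x_n)$ denotes a tuple in $Y$, and $u_i=u_{x_i}$. Let $\Sigma(x)$ be the open set of $y\in U$ for which $0$ is interior to the convex hull of the $u_i(y)$. For such $y$, let $\ori_x(y)=\pm1$ be the orientation of this Euclidean simplex, and let $\beta(y)\in\Delta^n$ be the barycentric coordinates of $0$. Thus $\sum\beta_iu_i(y)=0$, and $y$ minimizes the convex function $\sum\beta_i(y)\,d(\cdot,x_i)$.

Given an invariant Borel function $\chi\colon\tilde X\to[0,1]$ vanishing outside $U$, define the alternating invariant cochain
\[ \omega(x)=\int_{\Sigma(x)}\chi(y)\,\ori_x(y)\,dy. \]
An equivariant map $\tilde X\to Y$ turns singular cycles of $X$ into cycles of $\bar\Gamma$--orbits of tuples, without increasing norm.

\begin{lemma}\label{l:eval}
If a cycle $z$ of tuples represents $[X]$, then $\omega(z)=\int_X\chi$.
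\end{lemma}
\begin{proof}
For $b\in\Delta^n$, let $s_x(b)$ be the minimizer of $\sum b_i\,d(\cdot,x_i)^2$. These barycentric simplices are Lipschitz, equivariant and compatible with faces \cite{Kl}. Since $\tilde X$ is contractible, they turn $z$ into a fundamental cycle of $X$.

A point $y\in U$ equals $s_x(b)$ exactly when $\sum b_i\,d(y,x_i)u_i(y)=0$. By Carath\'eodory's theorem, a point of $U\smallsetminus\Sigma(x)$ in the image of $s_x$ lies in the image of a proper face. Such points form a null set. A point of $\Sigma(x)$ has exactly one preimage $b(y)$. Differentiating gives, almost everywhere,
\[ \sum db_i\otimes d(y,x_i)u_i=\tfrac12\sum b_i\,\Hess\,d(\cdot,x_i)^2. \]
The right side is positive definite, so the local degree of $s_x$ over $y$ is $\ori_x(y)$. Over almost every point, the local degrees of a fundamental cycle add up to $1$.
\end{proof}

\subsection{Volumes of simplices}
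Let $\nu$ be the finite measure $\prod\beta_i^{-1/2}\,d\beta$ on $\Delta^n$. Given $t>0$, call $y\in\Sigma(x)$ \emph{central} if the convex hull of the $u_i(y)$ contains the ball of radius $t$ about $0$.

\begin{lemma}\label{l:jac}
Every Borel set $A\subseteq\Sigma(x)$ satisfies $\Vol(A)\le C\nu(\beta(A))$. There is a $t>0$, depending only on $n$, for which the non-central points of $\Sigma(x)$ have volume less than $v_n/2$.
\end{lemma}
\begin{proof}
The map $\beta$ is locally Lipschitz. It is also injective. Indeed, if $\beta(y)=\beta(y')$ with $y\neq y'$, then $\sum\beta_i\,d(\cdot,x_i)$ is constant on $[y,y']$. By \eqref{e:hess} all the $u_i(y)$ are then tangent to this segment, which is impossible.

Put $H=\sum\beta_i\,u_i\otimes u_i$ and $\Lambda=|\det(u_1-u_0,\ldots,u_n-u_0)|$. Then $H$ has trace $1$, and $\det H=\Lambda^2\prod\beta_i$. Let $1-\theta^2$ be the largest eigenvalue of $H$. The others are at most $\min\{\theta^2,1/2\}$. Differentiating $\sum\beta_iu_i=0$ and using \eqref{e:hess}, we get
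\[ \frac1{|\mathrm{Jac}\,\beta|}\le\frac{2^n\Lambda}{\det(I-H)}\le\frac{C\Lambda}{\theta^2}\le C\theta^{n-3}\prod\beta_i^{-1/2}. \]
The area formula gives the first assertion.

Let $w$ be a unit eigenvector for the largest eigenvalue, and give $\beta_i$ the sign of $\langle u_i,w\rangle$. Since $\sum\beta_i\langle u_i,w\rangle=0$,
\[ \Bigl|\sum\pm\beta_i\Bigr|\le\sum\beta_i\bigl(1-\langle u_i,w\rangle^2\bigr)=\theta^2. \]
So the set where $\theta<t_1$ or $\min\beta_i<t_1$ is mapped by $\beta$ close to a finite union of hyperplanes. For small $t_1$ it has volume less than $v_n/4$. Outside this set $1/|\mathrm{Jac}\,\beta|\le C\Lambda/t_1^2$, so for small $t_2$ the points with $\Lambda<t_2$ also have volume less than $v_n/4$. At all remaining points, $0$ is at distance at least $t_1t_2/C$ from each face of the convex hull.
\end{proof}

We fix this $t$. At a central point the $u_i$ make angles of at least $2t$ with each other. Recall that for $y_0,y\in\bH^n$ and $\xi\in\partial\bH^n$,
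\begin{equation}\label{e:angle}
\angle_{y_0}(y,\xi)\ge t\quad\Longrightarrow\quad\angle_y(y_0,\xi)\le Ce^{-d(y_0,y)}.
\end{equation}
Fix $s_0\ge1$ so that the right side is at most $t/4$ when $d(y_0,y)=s_0$. Let $r_0$ be a sufficiently large constant, depending only on $n$.

Suppose $y_0$ is central for $x$ and lies at distance at least $r_0$ from $\mc D$. Lift it to $\mc N$. Let $\gamma_i$ be the ray in $\bH^n$ from $y_0$ in the direction $u_i(y_0)$, with endpoint $\xi_i$. The \emph{model} of $x$ at $y_0$ is the ideal simplex $\sigma$ spanned by the $\xi_i$. It contains $y_0$ and has orientation $\ori_x(y_0)$.

The simplex $\sigma$ is thin away from $y_0$. Namely, for each $y\in\sigma$, with $s=d(y_0,y)$, there is an $i$ such that
\begin{equation}\label{e:thin}
\angle_{y_0}(y,\xi_i)\le Ce^{-2s}\qquad\text{and}\qquad d(y,\gamma_i)\le Ce^{-s}.
\end{equation}
To see this, write $y=\sum b_iu_i(y_0)$ in the Klein model centered at $y_0$. Then $\cosh^{-2}s=\sum_{i<j}b_ib_j|u_i-u_j|^2\ge(1-\max b_i)/C$.

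Each ray $\gamma_i$ meets a horoball, because $x_i\in\mc D$. So we may define
\[ \lambda=\max\{e^{-d(y_0,B)}\mid B\in\mc H,\ d(B,\sigma)\le s_0\}\le e^{-r_0}. \]
Put $r=\log(1/\lambda)-2$. The convex set
\begin{equation}\label{e:Q}
Q=\{y\mid d(y,\sigma)\le s_0,\ d(y,y_0)\le r+1\}
\end{equation}
lies in $\mc N$. Lemma \ref{l:dir} applies, with this $Q$ and $r$, to each $x_i$.

\begin{proposition}\label{p:vol}
If $n\ge4$, then $\Vol(\Sigma(x))\le\Vol(\sigma)+C\lambda^2$. If $n=3$, the same holds with error $C\lambda^2\log(1/\lambda)$.
\end{proposition}
\begin{proof}
Let $s_1$ be a large constant, chosen before $r_0$, and put
\[ W=\{y\mid d(y,\sigma)\le1,\ d(y,y_0)\le r-s_1\}\subset Q. \]
Let $y\in W$ and $s=d(y_0,y)$. By \eqref{e:thin} there is an $i$ with $d(y,\gamma_i)\le d(y,\sigma)+Ce^{-s}$. For this index we use Lemma \ref{l:dir} with $h\ge r-s$. For $j\ne i$, either $s\le C$, or the angle $\vartheta=\angle_{y_0}(y,\xi_j)$ is at least $t$. In the second case
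\[ \sinh h=\sinh r\cosh s-\cosh r\sinh s\cos\vartheta\ge e^{r+s}/C. \]
The lemma therefore gives
\begin{align}
|u_i(y)-u_{\xi_i}(y)|&\le C\lambda^2e^{2s}d(y,\sigma)+C\lambda^2e^s,\notag\\
|u_j(y)-u_{\xi_j}(y)|&\le C\lambda^2\qquad(j\ne i).\label{e:others}
\end{align}
We fix $s_1$ and $r_0$ so large that, for all indices $j$,
\begin{equation}\label{e:all}
|u_j(y)-u_{\xi_j}(y)|\le\tfrac1{100}d(y,\sigma)+C\lambda^2e^s\le\tfrac1{50}.
\end{equation}
We will also use the angle of parallelism. If $y\notin\sigma$, each direction from $y$ to a finite or ideal point of $\sigma$ has inner product at least $\tanh d(y,\sigma)$ with the direction to the nearest point of $\sigma$.

First let $y\in\Sigma(x)\cap W$ and $y\notin\sigma$. Since $\sum\beta_ju_j(y)=0$, the last remark and \eqref{e:all} give $\tanh d(y,\sigma)\le d(y,\sigma)/100+C\lambda^2e^s$. Hence $d(y,\sigma)\le C\lambda^2e^s$. So if $k\le s\le k+1$, the point $y$ is within $C\lambda^2e^k$ of a hyperplane spanned by a face of $\sigma$. It is also within $Ce^{-k}$ of a segment of bounded length in some $\gamma_i$. Such points have total volume at most $C\lambda^2e^ke^{-(n-2)k}$. Summing over integers $0\le k\le r$ gives the stated error.

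Now let $y\in\Sigma(x)\smallsetminus W$, and put $\beta=\beta(y)$. The geodesic of $\tilde X$ from $y_0$ to $y$ leaves $W$ at some point $y'$, with unit tangent $w$. The convex function $\sum\beta_j\,d(\cdot,x_j)$ has its minimum at $y$, so
\begin{equation}\label{e:mono}
\sum\beta_j\langle u_j(y'),w\rangle\ge0.
\end{equation}
Suppose $d(y',\sigma)=1$. Both $-w$ and $u_{\xi_j}(y')$ point into $\sigma$, so their inner product is at least $2\tanh^2(1)-1>1/10$. By \eqref{e:all}, every term of \eqref{e:mono} is then negative, a contradiction.

Therefore $d(y_0,y')=r-s_1$. By \eqref{e:angle} and \eqref{e:others}, $|u_j(y')+w|\le C\lambda$ for all $j$ other than one index $i$. For these $j$ we have $\langle u_j(y'),w\rangle\le-1+C\lambda^2$, so \eqref{e:mono} gives $\beta_i\ge\frac12-C\lambda^2$. On the other hand $\beta_i\le\frac12$, because $\sum\beta_ju_j(y)=0$. The resulting $n+1$ slabs have $\nu$--measure at most $C\lambda^2$. By Lemma \ref{l:jac}, $\Vol(\Sigma(x)\smallsetminus W)\le C\lambda^2$.
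\end{proof}

\begin{lemma}\label{l:nbr}
Let $x$ and $x'$ agree except in the $j$th place. Let $y_0$ and $y_0'$ be central for $x$ and $x'$, both at distance at least $r_0$ from $\mc D$. Then $d(y_0,y_0')\le s_0$. If they are lifted to points of $\mc N$ at the same distance from each other, the vertices of the two models satisfy $\angle_{y_0'}(\xi_i,\xi_i')\le C\lambda^2$ for $i\ne j$, where $\lambda$ is the number attached to $x$ and $y_0$.
\end{lemma}
\begin{proof}
Suppose $d(y_0,y_0')>s_0$. Let $w$ denote the unit tangent field of $[y_0,y_0']$, and let $y$ be the point of this segment at distance $s_0$ from $y_0$. At least $n-1\ge2$ indices $i\ne j$ have $\angle(u_i(y_0),w)\ge t$. For these, $\angle(u_{\xi_i}(y),-w)\le t/4$. Apply Lemma \ref{l:dir} in the ball of radius $r_0-1$ about $y_0$. As $r_0$ is large, it gives $\angle(u_i(y),-w)\le t/2$. By convexity of $d(\cdot,x_i)$, this angle does not increase from $y$ to $y_0'$. So two of the directions at $y_0'$ make an angle at most $t$, contradicting centrality.

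The lift of $y_0'$ now lies in the set $Q$ of \eqref{e:Q}. The last assertion follows from Lemma \ref{l:dir}, with $h\ge r-s_0$.
\end{proof}

\subsection{Efficient cycles}
We can now prove the lower bounds.

\begin{proof}[Proof of Theorem \ref{t:main}(\ref{three})]
For $r\ge r_0$, let $\chi$ be the indicator function of the set of points at distance at least $r$ from $\mc D$. Then $\int_X\chi\ge\Vol(V)-Ce^{2r}\Theta$. If $|\omega(x)|>v_3/2$, Lemma \ref{l:jac} provides a central point at which $\chi=1$. Proposition \ref{p:vol} then gives $|\omega(x)|\le v_3+Ce^{-r}$. Apply Lemma \ref{l:eval}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(\ref{lower})]
Define a $\Gamma$--invariant function on $\bH^n$ by
\[ E(y)=\sum_{B\in\mc H}e^{-(n-\frac12)d(y,B)}. \]
Unfolding the integral gives $\int_VE=(2+\frac1{n-1})\sum A_i\le C\Theta$. Also $\log E$ is $n$--Lipschitz. Let $K$ be a large constant, to be fixed in terms of $n$; the constants $C$ do not depend on it. Put $\chi=\max\{0,1-KE\}$, regarded as a function on $\tilde X$ which vanishes on $\mc D$. Where $\chi>0$, the distance to $\mc D$ is at least $(\log K)/n\ge r_0$. By Lemma \ref{l:eval}, every cycle $z$ representing $[X]$ satisfies
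\[ \omega(z)\ge\Vol(V)-CK\Theta. \]
It therefore suffices to prove $\omega(z)\le v_n\|z\|_1$.

Rational cycles suffice to compute $\|X\|$ \cite[Lemma 3.1]{FM2}. Antisymmetrizing $z$ preserves $\omega(z)$ and does not increase the norm. After clearing denominators, we may thus assume that $z$ is antisymmetric and
\[ z=\sum_{x\in\mc F}\varepsilon(x)\,x,\qquad\varepsilon(x)=\pm1,\qquad\|z\|_1=|\mc F|, \]
where $\mc F$ is a finite multiset of orbits of tuples. For an antisymmetric chain the face maps satisfy $\partial_jz=(-1)^j\partial_0z$. So each $\partial_jz$ vanishes separately. Hence there are involutions $s^0,\ldots,s^n$ of $\mc F$ which reverse $\varepsilon$, such that $x$ and $s^jx$ have representatives agreeing outside the $j$th place.

Call $x\in\mc F$ \emph{good} if $\varepsilon(x)\omega(x)>v_n/2$. For good $x$, Lemma \ref{l:jac} provides a central point $y_x$ with $\chi(y_x)>0$ and $\ori_x(y_x)=\varepsilon(x)$. Let $\sigma_x$ be the model at $y_x$, and let $\lambda(x)\le K^{-1/n}$ be the associated number. Put
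\[ E(x)=E(y_x),\qquad\eta(x)^2=v_n-\Vol(\sigma_x)+\lambda(x)^2. \]
For the other $x$ put $\lambda(x)=E(x)=0$ and $\eta(x)^2=v_n/2$.

If $x$ is good, then $\Sigma(x)$ contains a ball of radius $1/C$ about $y_x$, because the $u_i$ are $C$--Lipschitz. On this ball $1-\chi\ge KE(x)/C$. With Proposition \ref{p:vol}, this shows that for all $x\in\mc F$,
\begin{equation}\label{e:each}
\varepsilon(x)\omega(x)\le v_n-\eta(x)^2-KE(x)/C+C\lambda(x)^2 .
\end{equation}
The following claim controls the last term on average.

\begin{claim}\label{c:avg}
There is a number $\kappa$, depending only on $n$ and $K$ and tending to $0$ as $K\to\infty$, such that
\[ \sum_{x\in\mc F}\lambda(x)^2\le\kappa\sum_{x\in\mc F}\bigl(\eta(x)^2+E(x)\bigr). \]
\end{claim}
\begin{proof}
Fix a positively oriented regular ideal simplex $(\zeta_0,\ldots,\zeta_n)$. Let $\rho_j$ be the reflection in the face opposite $\zeta_j$. Let $o$ be the foot of the perpendicular from $\zeta_n$ to the edge $\zeta_0\zeta_1$. It is fixed by $\rho_2,\ldots,\rho_n$. Give $G$ a left invariant Riemannian metric which is right invariant under the stabilizer of $o$.

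For good $x$, Theorem \ref{t:stab} gives $g_x\in G$ with
\[ \sgn(g_x)=\varepsilon(x),\qquad d(g_xo,y_x)\le C,\qquad\angle_{y_x}(g_x\zeta_i,\xi_i)\le C\eta(x)\ \text{ for all }i, \]
where the $\xi_i$ are the vertices of $\sigma_x$. Changing representatives and lifts multiplies $g_x$ on the left by an element of $\Gamma$. If $x$ and $s^jx$ are both good, then in $\Gamma\backslash G$,
\begin{equation}\label{e:step}
d(g_{s^jx},\,g_x\rho_j)\le C\bigl(\eta(x)+\eta(s^jx)\bigr).
\end{equation}
Indeed, with the lifts of Lemma \ref{l:nbr}, the element $g_x^{-1}g_{s^jx}$ reverses orientation and lies in a fixed compact set. As seen from $o$, it moves each $\zeta_i$ with $i\neq j$ by at most $C(\eta(x)+\eta(s^jx))$. Only $1$ and $\rho_j$ fix these $n$ points. So $g\mapsto(g\zeta_i)_{i\ne j}$ is an injective immersion of the orientation reversing component of $G$, and is bi-Lipschitz on compact sets. This proves \eqref{e:step}.

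For good $x$, let $B$ be a horoball realizing $\lambda(x)$, with center $p_B$. The $s_0$--neighborhood of $B$ meets $\sigma_x$, and subtends an angle at most $C\lambda(x)$ at $y_x$. By \eqref{e:thin} there is an index $i$, which we call the \emph{type} of $x$, with
\begin{equation}\label{e:type}
d(g_xo,B)\le\log(1/\lambda(x))+C,\qquad\angle_{g_xo}(g_x\zeta_i,p_B)\le C\eta(x).
\end{equation}
We treat type $n$. The other types follow by relabeling, which moves $o$ only a bounded distance.

For $\mu$ a power of $2$, let $\mc F_\mu$ be the set of good $x$ of type $n$ with $\mu/2<\lambda(x)\le\mu$. It is empty unless $\mu\le2K^{-1/n}$, so we may assume that $\mu$ is small. Put $\alpha=\mu^{1-1/(2n)}$. With $\theta$ as in Lemma \ref{l:equi}, let $k$ be the least integer such that $\theta^k\le\mu^{n-2}$. Thus $k\le C\log(1/\mu)$.

Choose letters $j_1,\ldots,j_k$ at random as in that lemma, and let $s^*$ be the identity. For $x\in\mc F$ put $x^l=s^{j_l}\cdots s^{j_1}x$, for $0\le l\le k$. Each map $x\mapsto x^l$ is a bijection of $\mc F$. Therefore
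\begin{equation}\label{e:count}
|\mc F_\mu|\le(k+1)\,\bigl|\{x\mid\eta(x)>\alpha\}\bigr|+\sum_{x\in\mc F}\mathbb P\bigl(x^k\in\mc F_\mu\text{ and }\eta(x^l)\le\alpha\text{ for all }l\bigr).
\end{equation}

In the last event all the $x^l$ are good. Right multiplication by $\rho_2,\ldots,\rho_n$ is isometric, so the errors in \eqref{e:step} simply add. Thus $g_{x^k}$ is within $Ck\alpha\le1$ of $g_x\rho_{j_1}\cdots\rho_{j_k}$ in $\Gamma\backslash G$. Applying \eqref{e:type} to $x^k$, we find $B\in\mc H$ with
\[ d(g_xo,B)\le\log(1/\mu)+C,\qquad\angle_o(\rho_{j_1}\cdots\rho_{j_k}\zeta_n,\ g_x^{-1}p_B)\le Ck\alpha. \]
At most $C\mu^{\frac12-n}E(x)$ horoballs satisfy the first inequality. For each of them, Lemma \ref{l:equi} bounds the probability of the second by $C(k\alpha)^{n-2}$. So \eqref{e:count} gives
\begin{align*}
\mu^2|\mc F_\mu|&\le Ck\,\mu^2\alpha^{-2}\sum\eta(x)^2+C\mu^{\frac52-n}(k\alpha)^{n-2}\sum E(x)\\
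&\le C\mu^{1/n}\log^{n}(1/\mu)\sum\bigl(\eta(x)^2+E(x)\bigr).
\end{align*}
Sum over the powers of two $\mu\le2K^{-1/n}$ and over the $n+1$ types.
\end{proof}

Now fix $K$ large and sum \eqref{e:each} over $\mc F$. By Claim \ref{c:avg}, the terms $C\lambda(x)^2$ are absorbed by the two negative terms. Hence $\omega(z)\le v_n|\mc F|$, as required.
\end{proof}

\appendix

\section{A stability theorem}\label{a:stab}

This appendix gives a quantitative form of the theorem of Haagerup and Munkholm. Fix a positively oriented regular ideal simplex $(\zeta_0,\ldots,\zeta_n)$ and a point $o\in\bH^n$.

\begin{theorem}\label{t:stab}
Let $n\ge4$ and $t>0$. There is a constant $C'$ with the following property. Let $\sigma$ be a nondegenerate ideal simplex whose vertices $\xi_i$, seen from a point $y$, make angles at least $t$ with each other. Then there is $g\in G$, with $\sgn(g)$ equal to the orientation of $\sigma$, such that $d(go,y)\le C'$ and
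\[ \angle_y(g\zeta_i,\xi_i)\le C'\sqrt{v_n-\Vol(\sigma)}\qquad\text{for all }i. \]
\end{theorem}
\begin{proof}
Represent the $\xi_i$ by future null vectors $w_i$. Put $P_{ij}=-\langle w_i,w_j\rangle$ and $q(a)=\sum_{i<j}P_{ij}a_ia_j$. Integrating in polar coordinates over the cone on $\sigma$ gives
\begin{equation}\label{e:volformula}
\Vol(\sigma)=c_n\,|\det P|^{1/2}\int_{\bR_+^{n+1}}e^{-q(a)}\,da,
\end{equation}
with $c_n>0$. So volume is continuous on tuples of distinct points, and smooth on nondegenerate ones. We may fix $y$, and then the tuples with angles at least $t$ form a compact set. By \cite{HM}, the maximum $v_n$ is attained only on the orbit $G\zeta$. It therefore suffices to show that the Hessian of volume is negative definite transverse to this orbit.

Near the orbit, the $w_i$ can be rescaled so that $P=P_0+T$. Here $P_0$ has zeros on the diagonal and ones elsewhere, and $T$ belongs to the space $\mc W$ of symmetric matrices with zero diagonal and zero row sums. The matrix $T$ is a transverse coordinate. As a representation of the symmetric group $S_{n+1}$, the space $\mc W$ is the irreducible Specht module of type $(n-1,2)$. The Hessian is invariant, so it is enough to check its sign in one direction.

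Put $u=a_0-a_1$ and $v=a_2-a_3$. From now on let $q=\sum_{i<j}a_ia_j$, and consider the forms $q+suv$. The corresponding matrices have $|\det P|=n(1-4s^2)$. Let $Z_k$ be the integral of $e^{-q}$ in $k+1$ nonnegative variables. By \eqref{e:volformula} it is finite for $k\ge2$. The second derivative of volume at $s=0$ is a positive multiple of
\begin{equation}\label{e:second}
\int u^2v^2e^{-q}\,da-4Z_n.
\end{equation}

If $a_0+a_1$ and the other variables are held fixed, then $q+u^2/4$ is constant. Moreover $(u^2+2)e^{u^2/4}$ is the derivative of $2ue^{u^2/4}$. Integrating first in $u$, and then in the same way in $v$, we get
\[ \int(u^2+2)e^{-q}=\int(v^2+2)e^{-q}=2I_1,\qquad\int(u^2+2)(v^2+2)e^{-q}=4I_2, \]
where
\[ I_1=\int_{a_0=0}a_1e^{-q},\qquad I_2=\int_{a_0=a_2=0}a_1a_3e^{-q}. \]
So \eqref{e:second} equals $4I_2-8I_1$.

On the face $a_0=0$, the integral of $(\partial q/\partial a_n)e^{-q}$ is $Z_{n-2}$. By symmetry, $(n-1)I_1=Z_{n-2}$. On $a_0=a_2=0$, homogeneity gives $\int qe^{-q}=\frac{n-1}2Z_{n-2}$. By symmetry, $(n-2)I_2=Z_{n-2}$. Thus \eqref{e:second} equals
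\[ -\frac{4(n-3)}{(n-1)(n-2)}\,Z_{n-2}<0. \qedhere\]
\end{proof}

\section{Random reflections about an edge}\label{a:equi}

Let $n\ge4$, and let $\zeta_i$, $\rho_j$ and $o$ be as in the proof of Claim \ref{c:avg}. We use the theorem of Bourgain and Gamburd \cite[Theorem 1]{BG} in the following form. If finitely many elements of $SO(3)$ with algebraic entries generate a dense subgroup, then their averaging operator has a spectral gap on $L^2(SO(3))$. (Lift them to $SU(2)$.) By the Peter--Weyl theorem, it follows that in any unitary representation of $SO(3)$, the distance from a vector to the invariant subspace is bounded by a constant times its largest displacement under these elements.

\begin{lemma}\label{l:equi}
Let $j_1,\ldots,j_k$ be independent random letters. Each equals $*$ with probability $1/2$, and is otherwise uniform in $\{2,\ldots,n\}$. Put $\rho_*=1$. There is $0<\theta<1$, depending only on $n$, such that for all $\xi\in\partial\bH^n$ and $\alpha>0$,
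\[ \mathbb P\bigl(\angle_o(\rho_{j_1}\cdots\rho_{j_k}\zeta_n,\xi)\le\alpha\bigr)\le C(\alpha^{n-2}+\theta^k). \]
\end{lemma}
\begin{proof}
The reflections $\rho_2,\ldots,\rho_n$ act on the normal space $\bR^{n-1}$ to the edge $\zeta_0\zeta_1$ at $o$. The direction of $\zeta_n$ lies in its unit sphere $S^{n-2}$. The unit normals of the mirrors form a basis of $\bR^{n-1}$, with mutual inner products $-1/(n-1)$. Since $n\ge4$, the angle $\arccos\frac1{n-1}$ is an irrational multiple of $\pi$.

Any three of the normals span a $3$--space. The pairwise products of the three reflections are rotations of this space of infinite order, with distinct axes. They generate a dense subgroup of its rotation group, and have algebraic entries in a Gram--Schmidt basis. So for $f\in L^2(S^{n-2})$ and $h$ in any one of these copies of $SO(3)$,
\begin{equation}\label{e:gap}
\|hf-f\|\le C\max_j\|\rho_jf-f\|.
\end{equation}
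The Lie algebras of these copies span $\mathfrak{so}(n-1)$. Each element of $SO(n-1)$ is therefore a product of boundedly many of their elements, and \eqref{e:gap} holds for all $h\in SO(n-1)$. Averaging over $h$ shows that $\|f\|\le C\max_j\|\rho_jf-f\|$ when $f$ has mean zero. The Markov operator
\[ R=\frac12+\frac1{2(n-1)}\sum_{j=2}^n\rho_j \]
is positive semidefinite, and $\langle f-Rf,f\rangle=\frac1{4(n-1)}\sum_j\|\rho_jf-f\|^2$. So its norm on functions of mean zero is at most some $\theta<1$.

We may assume $\alpha\le1$. The points of $S^{n-2}$ within $\alpha$ of $\xi$ lie in a ball of radius $2\alpha$. Let $f$ be the indicator function of the concentric ball of radius $3\alpha$. Let $D\subset S^{n-2}$ be the ball of radius $\alpha$ about $\zeta_n$. The probability in question is at most $R^kf(\zeta)$ for every $\zeta\in D$. Averaging over $D$, with respect to the normalized measure on the sphere, bounds it by
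\[ \int f+\theta^k\|f\|\,|D|^{-1/2}\le C(\alpha^{n-2}+\theta^k).\qedhere \]
\end{proof}

\end{document}
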